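\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathbf p}

\begin{document}
\title{Universality in the planar random-bond Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising model on the square lattice with i.i.d.\ couplings, whose law is an arbitrary probability measure with compact support in $(0,\infty)$. At the critical temperature, the quenched FK crossing probabilities converge to the conformally invariant limits of the pure model, and the FK interface converges to SLE$(16/3)$. The disorder is assumed neither weak nor self-dual. The proof writes the response to a single coupling as a Wronskian of discrete fermionic spinors, and controls it through the primitives of their squares.
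\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
Harris' criterion \cite{Har} decides whether impurities change a critical point from the sign of the specific heat exponent. For the planar Ising model this exponent is zero. Renormalization group computations \cite{DD,Sha,Lud} predict that bond disorder is then \emph{marginally irrelevant}: it causes logarithmic corrections, but leaves unchanged the conformally invariant scaling limit, which is known rigorously for the pure model \cite{Smi,CS12,CDHKS}. We prove the second half of this prediction for FK crossings and interfaces.

Our starting point is the treatment of the energy density by Hongler and Smirnov \cite{HS}. They read the energy of a bond from a discrete fermionic spinor, and bound that spinor through a primitive of its square. In a random environment, inserting the energy of a bond amounts to differentiating with respect to its coupling. We find that such a derivative is the Wronskian of two spinors. The primitives of their squares bound the sum of the squared derivatives by an area, whatever the couplings are. The fluctuations caused by the disorder thus become a question about Lipschitz surfaces.

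Let the couplings $J_e$ be i.i.d., with a law $\nu$ that has compact support in $(0,\infty)$. In the FK representation at inverse temperature $\beta$, a set of open bonds has weight $2^{\#\mathrm{clusters}}\prod_{e\ \mathrm{open}}(e^{2\beta J_e}-1)$. We write $\phi$ for these quenched measures, $\phi^0,\phi^1$ for the free and wired ones in infinite volume, and $\PP,\EE$ for the disorder. Their monotonicity and Markov properties \cite{Gri} are used freely. The critical point $\beta_c$ is the threshold for an infinite cluster under $\phi^1$, that is, for spontaneous magnetization.

\subsection{The critical scaling limit}
\begin{thm*}
For every such law $\nu$, at $\beta=\beta_c$, the quenched FK crossing probabilities and the quenched law of the FK interface converge in probability to the scaling limits of the critical pure model.
\end{thm*}

The precise statement is Theorem \ref{main}. Mahfouf \cite{Mah} obtained SLE$(16/3)$ for disorder that vanishes with the mesh, by differentiating spinors with respect to the couplings. The closest results are three recent preprints on disorder of fixed, sufficiently small strength. They give SLE$(16/3)$ \cite{OA1} and SLE$(3)$ \cite{OA2} for symmetric two-valued couplings, and SLE$(3)$ for general bounded laws \cite{OA3}. We do not use them. Our argument has no small parameter, and it does not rely on self-duality to locate $\beta_c$. It gives no rate of convergence, and we do not treat spin interfaces or diluted bonds.

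The proof has three ingredients:
\begin{itemize}
\item a convergence theory for spinors with no assumption on the local geometry;
\item a concentration estimate, which expresses the irrelevance of the disorder;
\item a rigidity theorem, by which conformal invariance is carried from the pure model to $\nu$ along a family of laws.
\end{itemize}
The surfaces that we use are Chelkak's s-embeddings \cite{Che}. The comparison principle for them is due to Park (see \cite{Che}), and the associated random walks come from \cite{KS,CLR}. Other borrowed arguments are credited where they appear.

\subsection{Graph notation}
\begin{itemize}
\item A vertex $z=x+iy$ of $\mathbb Z^2$ is \emph{black} if $x+y$ is even and \emph{white} otherwise. \emph{Edges} are unit segments and \emph{squares} are unit faces. The spins sit on the black vertices. Each square $e$ carries one \emph{bond}, its black diagonal, and one dual bond.
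\item An \emph{environment} is a family of angles $\theta_e\in(0,\pi/2)$, given by $\tan\theta_e=\sinh2\beta J_e$. We write $\partial_e=\partial/\partial\theta_e$. The angles stay in a fixed compact interval, on which constants $c,C$ may depend.
\item \emph{Symmetries} are the isometries of $\mathbb Z^2$ that preserve colors. The other isometries, combined with $\theta\mapsto\pi/2-\theta$, realize Kramers--Wannier duality.
\item We put $B_R=[-R,R]^2$ and write $D(z,r)$ for discs.
\item A \emph{polygon} is the union of the squares inside a simple lattice cycle, with $2k$ boundary edges chosen as \emph{legs}. Removing the legs must leave $2k$ \emph{arcs}, each with both ends of one color. The arcs with black ends are wired, separately from one another, and the others are free. A vertex of an arc is \emph{fixed} if it has the color of the ends, and \emph{reflecting} otherwise.
\item Domains with legs \emph{converge} to $\Omega$ if their uniformizing maps from the unit disc converge locally uniformly to one for $\Omega$, and the preimages of the legs tend to distinct points.
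\end{itemize}

\subsection{Crossing probabilities and interfaces}
For a polygon with four legs, let $P$ be the probability that its two wired arcs are connected. A polygon with two legs has an interface $\gamma$ from one leg to the other.

\begin{thm}\label{main}
Let $\beta=\beta_c$, and let $\Omega_n$ be deterministic polygons such that $\Omega_n/n$ converges to $\Omega$.

\textup{(i)} Suppose that there are four legs. Map $\Omega$ to the half-plane so that the wired arcs become $(x_1,x_2)$ and $(x_3,x_4)$, with $x_1<\dots<x_4$. Then, in $\PP$-probability,
\begin{equation}\label{cross}
P(\Omega_n)\to\frac{\sqrt\varrho}{1+\sqrt{1-\varrho}},\qquad
\varrho=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.
\end{equation}

\textup{(ii)} Suppose that there are two legs, that $\Omega$ is a Jordan domain, and that the uniformizing maps converge uniformly. Then the quenched law of $\gamma/n$ converges in $\PP$-probability to chordal SLE$(16/3)$, for the uniform distance modulo reparametrization.
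\end{thm}

\subsection{Discrete fermionic spinors}
\subsubsection{Solutions and primitives}
An edge with black end $b$ and white end $w$ has two \emph{lifts}, the two values of $\sqrt{b-w}$. A lift is continued by continuity when the edge turns around one of its ends. A \emph{spinor} is a real function of lifts that takes opposite values on the two lifts of an edge.

List the vertices $v_0,\dots,v_3$ of a square $e$ clockwise, with $v_0$ black. Let $c_j$ be lifts of the edges $v_{j-1}v_j$, each continued from the previous one inside $e$, so that $c_4$ is opposite to $c_0$. Put $(n_0,\dots,n_4)=(1,e^{i\theta_e},i,ie^{i\theta_e},-1)$. A spinor $X$ is a \emph{solution} on $e$ if
\[
X(c_j)=\langle X_e,n_j\rangle\quad\text{for some }X_e\in\mathbb R^2=\mathbb C .
\]
For $\theta=\pi/4$ this is s-holomorphicity. Two solutions have a Wronskian $(X\wedge Y)_e=\det(X_e,Y_e)$. Since $n_0\perp n_2$ and $n_1\perp n_3$, they also have a primitive, defined up to a constant by
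\[
H_{XY}(b)-H_{XY}(w)=X(c)Y(c),\qquad c=bw .
\]
It is extended inside the squares in Section \ref{integration}. We write $H_X=H_{XX}$. A \emph{frame} is a pair with $X\wedge Y>0$, and to a frame we attach
\[
S=H_X-H_Y+2iH_{XY},\qquad Q=H_X+H_Y .
\]

\subsubsection{The spinor of a polygon}
Let $V(\Omega)$ be the space of solutions on $\Omega$ such that $X(c')=-X(c)$ at every reflecting vertex. Here $c,c'$ are its two boundary edges, continued through the inside of $\Omega$. For $X\in V(\Omega)$, the function $H_X$ is constant on the fixed vertices of each arc.

If there are two legs, continue a lift of the final leg backwards along $\gamma$. Let $X(c)$ be the probability of meeting the lift $c$, minus that of meeting its opposite. This is Smirnov's observable, and it belongs to $V(\Omega)$; the proof in \cite[Section 2]{CS12} is local and applies to any planar graph and any angles. We normalize $H_X$ to be $1$ on the wired arc and $0$ on the free arc, and call it the \emph{potential} of $\Omega$.

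\subsubsection{The spinors of a strip}
For $|\tau|\le1$ consider the strip $-2n\le y-\lfloor\tau n\rfloor\le2n+1$, with one side wired and the other free. A column of open bonds makes the two halves of the strip independent, and $\gamma$ passes it once, with a deterministic winding. Such columns have conditional probability at least $c^n$. So the spinors of long rectangles converge, up to sign, uniformly in the environment and regardless of the conditions at the ends. We denote the limit by $X^\tau$ if the top is wired, and by $Y^\tau$ if the bottom is. Their potentials are $u^\tau$ and $v^\tau$.

\subsection{Convergence results and proof of Theorem \ref{main}}
\begin{defn}
Given a sequence of environments, \emph{charts} on an open set $U\subset\mathbb C$ are homeomorphisms $S_n$ from subsets of the lattice plane onto sets that exhaust $U$, such that the images of the squares have diameter tending to $0$, locally uniformly. They are \emph{conformal} if the following holds for all $z_0\in U$ outside a locally finite set. For every harmonic polynomial $g$ with $\nabla g(z_0)\ne0$ and every $\eps>0$, there are arbitrarily small $r$, and solutions $W_n$ near $\overline D(z_0,r)$, with
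\[
\limsup_n\sup_{D(z_0,r)}|H_{W_n}-g|\le\eps r^2 .
\]
\end{defn}

Here and below, lattice objects are read through $S_n$. Conformality is preserved by duality, by conformal changes of coordinate, and by $o(1)$ changes of $S_n$.

\begin{prop}\label{flat}
Suppose that the maps $S_n$ of a sequence of frames are homeomorphisms onto sets exhausting $U$, and that $Q_n\to0$ locally uniformly. Then the $S_n$ are conformal charts.
\end{prop}

We call such frames \emph{flat}.

\begin{prop}\label{conv}
Suppose that polygons converge in conformal charts, and that they stay in a compact subset of $U$ unless $U=\mathbb C$. With two legs, the potential converges locally uniformly to the harmonic measure of the wired arc. With four legs, \eqref{cross} holds.
\end{prop}

Enumerate the triples formed by a rational disc, a rational arc of its boundary and a smaller concentric rational disc. Approximate the $k$th disc and arc, at scale $n$, by a polygon with two legs. Let $\delta_{n,k}$ be the largest difference between its potential and the harmonic measure on the smaller disc, and put $\delta_n=\sum_k2^{-k}\delta_{n,k}$. This is a continuous function of the environment.

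\begin{prop}\label{zeroone}
The charts $z/n$ are conformal on $\mathbb C$ if and only if $\delta_n\to0$. For a sequence of i.i.d.\ environments, suppose that there are events $G_n$ of probability at least $1/2$, and a disc on which these charts are conformal for every choice of environments in $G_n$. Then $\delta_n\to0$ in probability.
\end{prop}

We now join $\nu$ to the pure model. For $\pp=(t,b)\in\mathcal P=[-1,1]\times[-b_0,b_0]$, define the angles by $\log\tan\theta_e=\kappa_\pp(J_e)$, where
\[
\kappa_{(t,b)}(J)=t\log\sinh(2e^bJ)+(1-t)b\quad(t\ge0),\qquad\kappa_{-\pp}=-\kappa_\pp .
\]
The origin is the critical pure model, the side $t=1$ is our model with $\beta=e^b$, and $-\pp$ is dual to $\pp$. We take $b_0$ so large that, for $|b|=b_0$, either the open or the dual-open bonds are dominated by subcritical Bernoulli percolation. Put
\[
\Delta_n(\pp)=\max(\EE_\pp\delta_n,\EE_{-\pp}\delta_n).
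\]
The key theorem says that a nearly conformal model differs from a conformal one only by a deterministic mass $m$.

\begin{thm}\label{key}
There are $\eps_0,r_0>0$ with the following property. Suppose that $\Delta_n(\pp_n)\le\eps_0$ along a sequence $n\to\infty$. Along a subsequence there are constants $|m|\le1$ and $a\in[\frac18,\frac12]$, and events of probability at least $3/4$ on which, for a suitable choice of sign, $(X,Y)=(X^0,\pm Y^0)$ is a frame on $B_{r_0n}$ with $S$ injective. On these events, uniformly in $x+iy=z/n\in B_{r_0}$ and up to additive constants,
\[
H_X\to a\int_0^ye^{ms}ds,\qquad H_Y\to-a\int_0^ye^{-ms}ds,\qquad H_{XY}\to-ax .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Passing to smaller scales.} For every $\eps>0$ and all large $K$, we have for $n\ge n(\eps,K)$ and all $\pp$
\begin{equation}\label{down}
Kn\le N\le K^2n,\quad\Delta_N(\pp)\le\eps_0\quad\Longrightarrow\quad\Delta_n(\pp)\le\eps .
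\end{equation}
Otherwise, for a sequence $K\to\infty$, choose counterexamples for which the error in Theorem \ref{key} at scale $N$ is below $K^{-3}$. The limit there has $Q=O(|z|^2)$ and $S=-2iaz+O(|z|^2)$. After rescaling to scale $n$, the frames are therefore flat, and $S$ tends to a multiple of $z/n$. Propositions \ref{flat} and \ref{zeroone} give $\Delta_n\to0$, a contradiction.

\emph{One large scale.} We claim that for large $n$ the set $\{\Delta_n\le\eps_0\}$ meets $\partial\mathcal P$. In the critical pure model, $X+iY=\sqrt{(b-w)/n}$ is a flat frame with $S=z/n$, so $\Delta_n(0)\to0$. Suppose that the claim fails. The component of $0$ in $\{\Delta_n<\eps_0\}$ then stays away from $\partial\mathcal P$. The outer boundary $\mathcal L$ of its closure is connected, is invariant under $\pp\mapsto-\pp$, and lies in $\{\Delta_n=\eps_0\}$.

With $Q=u^0+v^0-1$ and $l=\lfloor r_0n\rfloor$, put
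\[
\mathcal N=\sum_{x=0,1}\big(Q(x+il)+Q(x-il)-2Q(x)\big),\qquad
\mathcal P^\pm=\{\pp:\PP_\pp(\pm\mathcal N>0)>\tfrac12\}.
\]
The sets $\mathcal P^\pm$ are open and disjoint. The duality $x\mapsto1-x$ replaces $(u^0,v^0)$ by $(1-v^0,1-u^0)$, so $\mathcal P^-=-\mathcal P^+$. Hence some $\pp_n\in\mathcal L$ belongs to neither set. If this happens for infinitely many $n$, apply Theorem \ref{key} to $\pp_n$. For $m\neq0$ the limit of $\mathcal N$ has the sign of $m$, which contradicts the choice of $\pp_n$. For $m=0$ the frames are flat and $\Delta_n(\pp_n)\to0$, which contradicts $\pp_n\in\mathcal L$. This proves the claim.

\emph{All large scales.} By \eqref{down} and \eqref{cross}, the sides $|b|=b_0$ do not meet $\{\Delta_n\le\eps_0\}$ for large $n$. By symmetry, this set contains a point with $t=1$. Fix an integer $K$ for which \eqref{down} holds with $\eps=\eps_0$, take $n=K^j$, and iterate \eqref{down}. Letting $j\to\infty$, compactness gives a point $\pp_*=(1,\log\beta_*)$ with $\Delta_{K^i}(\pp_*)\le\eps_0$ for all large $i$. Applying \eqref{down} once more, with arbitrary $\eps$, we get $\Delta_n(\pp_*)\to0$.

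So at $\beta_*$ every sequence of scales has a subsequence along which the charts $z/n$ are almost surely conformal. Proposition \ref{conv} gives (i) at $\beta_*$. Appendix A shows that $\beta_*=\beta_c$, and Appendix B deduces (ii).
\end{proof}

\subsection{Plan of the proof}
\begin{itemize}
\item Section 2 contains the exact identities, including the area bound on the response to the couplings (Proposition \ref{response}).
\item Section 3 proves Propositions \ref{flat}--\ref{zeroone} and the precompactness of spinors (Proposition \ref{compact}).
\item Section 4 proves concentration (Proposition \ref{conc}).
\item Section 5 identifies the limit and proves Theorem \ref{key}.
\end{itemize}

\section{Analysis of the Spinors in a Fixed Environment}

\subsection{Discrete integration}\label{integration}
Let $\vartheta_j$ be the angle from $n_j$ to $n_{j+1}$. Following \cite{Che}, define $H_{XY}$ at the center $o$ of a square by
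\[
H_{XY}(v_j)-H_{XY}(o)=\tfrac12(-1)^j\cos\vartheta_j\,\big(X(c_j)Y(c_{j+1})+X(c_{j+1})Y(c_j)\big),
\]
and extend it affinely to the four triangles. This is consistent because $n_j=\cos\vartheta_{j-1}\,n_{j-1}+\cos\vartheta_j\,n_{j+1}$. The same identity gives the triangle with base $c$ an orientation-preserving affine coordinate $\omega$, of total area $\frac14\sin2\theta_e$, in which
\[
2\,dH_{XY}=X(c)\langle Y_e,d\omega\rangle+Y(c)\langle X_e,d\omega\rangle .
\]
It follows that
\begin{equation}\label{jac}
dH_{XZ}\wedge dH_{YZ}=\tfrac12Z(c)^2(X\wedge Y)_e\,d^2\omega,\qquad dH_X\,dH_Y\le(dH_{XY})^2 ,
\end{equation}
the inequality holding in every direction.

For a frame, $S$ has Jacobian $(X(c)^2+Y(c)^2)(X\wedge Y)_e$. The gradient of $Q$ with respect to $S$ is the unit vector along $(X(c)+iY(c))^2$, which is the direction of the image of $c$. Any solution can be written as $Z_e=\alpha_eX_e+\alpha_e'Y_e$, and we call $(\alpha_e,\alpha'_e)$ its \emph{coefficients}. If they are bounded by $L$, then $H_{XZ},H_{YZ}$ are locally $CL$-Lipschitz functions of $S$, and $H_Z$ is locally $CL^2$-Lipschitz.

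A piecewise affine map with positive Jacobian is open, and winding numbers count its preimages. In particular, it is injective on a compact set if it is close enough to a homeomorphism on a neighborhood of that set.

\subsection{Maximum principles}
Arbitrary values on the edges of one horizontal and one vertical line extend uniquely to a solution on $\mathbb Z^2$, quadrant by quadrant. So the zeros of a solution on a finite set can be removed by adding a small global solution.

Let $X$ have no zeros, and put $a_{e,v_j}=\sin\vartheta_j/(X(c_j)X(c_{j+1}))$. Exactly one of these four numbers is negative. We say that $e$ \emph{marks} the corresponding vertex. A lift changes sign after a full turn, so an inner vertex has an odd number of marks. So does a reflecting vertex at which $X$ satisfies the boundary condition.

\begin{lem}\label{marks}
\textup{(a)} For every solution $Y$, the value of $H_{XY}$ at a marked vertex is a strict convex combination of its other three values on the marking square, with weights independent of $Y$. From every marked vertex of a finite region, steps of this kind lead to an unmarked vertex without decreasing $H_{XY}$, and likewise without increasing it.

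\textup{(b)} If $Z_e=0$ on an inner square, there are arbitrarily small global solutions $W$ such that $Z+W$ marks some vertex of $e$ three times.
\end{lem}

\begin{proof}
Take a vector $T$ with $\det(X_e,T)=1$, and put $t_j=\langle T,n_j\rangle/X(c_j)$. Then $a_{e,v_j}=t_{j+1}-t_j$. Summation by parts gives
\begin{equation}\label{mean}
\sum_va_{e,v}=0,\qquad\sum_va_{e,v}H_{XY}(v)=-\sum_j(-1)^j\langle T,n_j\rangle Y(c_j)=0 .
\end{equation}
Thus $H_{XY}$ is harmonic for a random walk. This walk reaches an unmarked vertex, since it always has a step that strictly increases $H_X$. Its maximum principle gives (a).

For (b), first add a solution that vanishes on $e$, chosen so that the sum is nonzero on the four adjacent squares. Then add a much smaller generic one. Each adjacent square now marks an end of the edge that it shares with $e$. Together with the mark of $e$, this puts five marks on four vertices.
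\end{proof}

We apply (a) to differences $H_\xi-H_W=H_{\xi+W,\,\xi-W}$ with $\xi\in V(\Omega)$. If a reflecting vertex is unmarked for $\xi+W$, then $|\xi|\le\max|W|$ on its two boundary edges. Therefore
\begin{equation}\label{bdry}
|H_\xi(v)-H_\xi(\text{arc of }v)|\le\max W^2\qquad\text{at every unmarked boundary vertex }v .
\end{equation}

\subsection{Boundary values}
We say that an arc \emph{floats} if its two legs are joined around the outside. It then behaves as one reflecting vertex. When only two legs remain, Smirnov's observable is defined as before. It has no zeros for almost every $\theta$, since its numerator at each edge is a nonzero polynomial in the bond weights: the interface of a spanning tree visits every edge.

\begin{lem}\label{space}
\textup{(a)} For $\xi\in V(\Omega)$, the function $H_\xi$ obeys the maximum and minimum principles at inner vertices, reflecting vertices and floating arcs. With $2k$ legs, $\dim V(\Omega)=k$, and $\xi$ is determined by its values $\xi_j$ on the legs.

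\textup{(b)} Suppose that there are four legs, possibly after some arcs are made to float, and put $\Theta=2\arctan P$. Up to fixed signs, the $\xi_j$ are the values of a solution on one square of angle $\Theta$. If $A,B\in V(\Omega)$ correspond to the vectors $1,i$, then $\partial_e\Theta=\pm(A\wedge B)_e$, with a sign independent of $e$.
\end{lem}

\begin{proof}
(a) At a white local maximum, $\xi$ vanishes on all adjacent edges. Around a black one, some square has $\xi(c_0)\xi(c_1)\le0$. There $|\xi(c_2)|\sin\theta_e=|\xi(c_1)|+|\xi(c_0)|\cos\theta_e$, while maximality gives $|\xi(c_2)|\le|\xi(c_1)|$. So $\xi_e=0$, and the argument continues around the vertex. Minima are dual. Hence the leg values determine $\xi$. They satisfy $\sum(-1)^j\xi_j^2=0$, so $\dim V\le k$. There are $k$ more unknowns than equations.

(b) The map $(\xi_0,\xi_2)\mapsto(\xi_1,\xi_3)$ is orthogonal. If a wired arc floats, the observable has leg values of modulus $(1,1,P,P)$. If a free arc floats, they are $(P_*,1,1,P_*)$ with $P_*<1$. So the map is not diagonal, and up to signs it is the rotation by $\Theta$. In particular $P_*=\tan(\pi/4-\Theta/2)$.

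The sum $\sum_j(-1)^jA(c_j)\,\partial_eB(c_j)$ equals $-(A\wedge B)_e$ on $e$, and vanishes on the other squares. When we add over all squares, only the legs remain, and they give $\pm\partial_e\Theta$.
\end{proof}

\subsection{The response to one coupling}
\begin{prop}\label{response}
Let $\Omega$ have two legs, with spinor $X$ and potential $h$. Fix an inner vertex $z$, and put $\mu_e=\frac12\partial_eh(z)$.

\textup{(a)} We have $\mu_e\ge0$. When $\theta_e$ alone varies, $\mu_e$ changes by a bounded factor. The same holds for $\partial_e\Theta$ in a polygon with four legs.

\textup{(b)} Let $\Omega$ be a rectangle of odd height whose wired arc is its top side, and suppose that $X$ has no zeros. Glue the two boundary edges at each reflecting vertex. On each of the sets $U^\pm=\{\pm(h-h(z))>0\}$ there is a frame $(X,Y)$ with $X\wedge Y=\mu$, such that:
\begin{itemize}
\item $(H_X,H_{XY})$ is a homeomorphism onto a triangle of diameter at most $C$;
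\item $S$ is injective, $|S|\le C$, and $Q$ is a $1$-Lipschitz function of $S$.
\end{itemize}
In particular, the numbers $\mathsf a_e=\mu_e(|X_e|^2+|Y_e|^2)$ satisfy
\begin{equation}\label{area}
2\sum_e\mu_e^2\le\sum_e\mathsf a_e\le C .
\end{equation}
\end{prop}

\begin{proof}
(a) By continuity, assume that $X$ has no zeros. By Euler's formula there are as many squares as non-fixed vertices, so marking is a bijection between them. Repeat \eqref{mean} with $\partial_fX$ in place of $Y$. This gives $\sum_va_{e,v}\,\partial_fh(v)=-2\cdot\mathbf 1_{e=f}$. Hence $\mu_f$ is a positive multiple of the Green function of the walk, from $z$ to the vertex marked by $f$, and
\begin{equation}\label{adj}
\sum_e\mu_ea_{e,v}=-\mathbf 1_{v=z}\qquad\text{for non-fixed }v .
\end{equation}
When $\theta_e$ alone varies, $X$ and $P$ are affine functions of $\phi(e\text{ open})\in(0,1)$. So $P$ and $h(z)$ are increasing polynomials of degree at most $2$ in this variable. Their derivatives are comparable on compact subintervals.

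(b) We first show that $\mu>0$. After gluing, the rectangle is a quadrangulation of the sphere whose only double edge is the pair of legs. Suppose that the walk from $z$ can visit $F$ marked vertices. Their $F$ squares have at most $F+2$ vertices in all. By Euler's formula, every other face of the graph that they form has degree $2$. So these are all the squares.

Define $t$ on edges by $t(c_{j+1})-t(c_j)=\mu_ea_{e,v_j}$, with $t=0$ on the first leg, and put $Y=tX$. By \eqref{adj}, $t$ is well defined except for an increment $\pm1$ around $z$. The proof of Lemma \ref{marks} shows that $Y$ is a solution with $X\wedge Y=\mu$. Write $s=H_{XY}$ and $q=H_Y$, both normalized to vanish on the first leg.

By \eqref{jac} and Lemma \ref{marks}, $h$ has no inner extremum. So $U^\pm$ are connected and simply connected, and their common boundary is a simple arc through $z$ joining the legs. On each of them take the branch of $Y$ continued from the first leg. Summing \eqref{mean} against $\mu$ shows that $|t|$ equals $h(z)$ or $1-h(z)$ on the second leg. Thus $(h,s)$ maps $\partial U^\pm$ to the line $h=h(z)$ and two segments with $|ds/dh|\le1$. By \eqref{jac} and degree, it is a homeomorphism onto a triangle.

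Integrating the inequality in \eqref{jac} along segments of this triangle gives $\Delta h\,\Delta q\le(\Delta s)^2$ for any two of its points. This says that $|\Delta Q|\le|\Delta S|$, and it makes $S$ injective. It also gives $dq\le dh$, for increasing $h$, along segments through the apex. Hence $q\ge-1$ on $U^+$ and $q\le1$ on $U^-$. On the common boundary, the two branches of $q$ differ by $0$ or $\pm2(s-s(z))$. So $q$ is bounded there, and then everywhere, by the same segments. Finally, the branches of $Y$ on one square differ by bounded multiples of $X$. Thus $\mathsf a_e$ is comparable to the $S$-area of $e$, and \eqref{area} follows.
\end{proof}

The inequality $\mu_e\ge0$ holds for all angles in $(0,\pi/2)$. Sending the angles of a boundary row to $0$ or $\pi/2$ moves a side of a strip. Hence $u^\tau$ is nonincreasing in $\tau$, and $v^\tau$ is nondecreasing.

\section{Convergence of the Spinors in Conformal Charts}

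\subsection{Flat frames}
The next proof combines Rad\'o's three-point condition \cite{Rad} with Tutte's planarity argument \cite{Tut}.

\begin{proof}[Proof of Proposition \ref{flat}]
The function $Q$ has unit slope along every edge and on every triangle, so the images of the squares are small. Take $z_0=0$. After multiplying $X+iY$ by a constant, we may assume that $X$ has no zeros and that $g=\frac12\Re z+\frac12g_2+O(|z|^3)$, where $g_2=\Re(bz^2)$.

The map $T=S+Q=2H_X+2iH_{XY}$ has positive Jacobian and is close to $S$, so it is injective near $0$. It sends each square to a quadrilateral in which the marked vertex is a strict convex combination of the other three. Run the walk of Lemma \ref{marks} in this picture. Shorten the steps that leave $D(0,r)$ so that they end on its boundary circle, and adjust their probabilities to keep a martingale. Let $\mathsf u$ be the harmonic function with boundary values $g_2$. On the vertices of a quadrilateral inside the disc, $\mathsf u$ agrees with an affine function $l$.

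We claim that $|\nabla l|\le10|b|r$. Otherwise $g_2-l$ has just one maximum and one minimum on the circle. Two vertices cannot block all paths of the walk from the quadrilateral to the circle, since optional stopping would then put the quadrilateral on a segment. By Menger's theorem there are three disjoint such paths. Stop each at its first vertex that lies on the circle or has a step to $\{\mathsf u\ne l\}$. Along the stopped paths $\mathsf u=l$, so at most two of them end on the circle. An inner endpoint has steps to both $\{\mathsf u>l\}$ and $\{\mathsf u<l\}$. By the maximum principle, each of these sets is connected once its arc of the circle is added. An endpoint on the circle touches both arcs. These two sets, the quadrilateral and the three paths form a planar $K_{3,3}$ minor, which is impossible.

Define $Z$ by $H_{XZ}=\mathsf u$. It is a solution, with coefficients $O(r)$. Along a subsequence, $H_{XZ}+iH_{YZ}$ converges to a Lipschitz function $I$ of $z=S$. Adding a combination of $X,Y$ to $Z$ adds an arbitrary complex multiple of $z$ to $I$. By \eqref{jac} and the weak continuity of Jacobians, $|\partial I+w|\ge|\bar\partial I|$ almost everywhere, for all $w\in\mathbb C$. So $I$ is holomorphic. Affine barriers show that $\Re I=g_2$ on the circle, and hence inside. Therefore $H_{X+Z/4}=g+O(r^3)+o(1)$ on $D(0,r/2)$.
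\end{proof}

\subsection{The primitives}
In Sections 3.2--3.4 the charts are conformal, and polygons are as in Proposition \ref{conv}.

\begin{lem}\label{dirichlet}
If $H_{Z_n}$ is bounded, its upper limit is subharmonic and its lower limit is superharmonic. Suppose that polygons converge, that $\xi_n\in V(\Omega_n)$, and that the values of $H_{\xi_n}$ on the arcs converge. Then $H_{\xi_n}$ tends to the bounded harmonic function with these boundary values.
\end{lem}

\begin{proof}
Let $\bar h(z)=\limsup_{n\to\infty,z'\to z}H_{Z_n}(z')$. Suppose that $\bar h-\varphi$ has a strict local maximum at a non-exceptional point $z_0$, where $\varphi=g-a|z-z_0|^2$ with $g$ a harmonic quadratic and $a>0$. We may assume that $\nabla g(z_0)\ne0$. Indeed, make the Hessian of $\varphi$ invertible and translate $\varphi$ slightly. If the maximum always stayed at the critical point, adding the inequalities for two translates would give $D^2\varphi\ge0$. Now take $W_n$ from the definition, with $\eps<a/3$. Then $H_{Z_n}-H_{W_n}$ violates Lemma \ref{marks}(a). The exceptional points are removable, by the maximum principle for $H_{Z_n}$. The lower limit is treated in the same way.

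Consider a component of the intersection of $\Omega_n$ with an open set, and suppose that it meets only one arc. By \eqref{bdry}, the same proof applies to the positive or negative part of $H_{\xi_n}-H_{\xi_n}(\text{arc})$ on that component, extended by $0$. The open set may also be an immersed surface.

Let $p\notin\Omega_n$. In the annulus $r<|z-p|<4r$, choose an immersed tube that starts at a given point with $|z-p|=2r$, goes around $p$, and crosses itself. A path along the whole tube surrounds $p$, so it cannot lie in $\Omega_n$. The subharmonic limit associated with the component of the starting point therefore vanishes near the far end of the tube. At the starting point it is at most $1-c$ times its supremum. Iterating over scales, we obtain
\[
|H_{\xi_n}(z)-H_{\xi_n}(\text{arc})|\le C(|z-p|/r)^c+o(1)
\]
whenever the component of $z$ in $\Omega_n\cap D(p,r)$ meets only that arc. This is the weak Beurling estimate. As in \cite[Section 3]{CS11}, it gives the upper and lower limits the required values at every unmarked prime end. They are bounded, so they coincide.
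\end{proof}

This proves the first half of Proposition \ref{conv}. Next we identify a reference family of spinors. As in \cite{HS}, the point is the sign of a normal derivative.

\begin{lem}\label{hexagon}
Let $\partial\Omega_n$ converge uniformly to the unit circle, with six legs tending to the sixth roots of unity. Along a subsequence, $V(\Omega_n)$ can be identified with the space of real trigonometric polynomials $T$ of degree at most $1$, in such a way that
\[
|\xi_j|\to|T(\pi j/3)|,\qquad H_\xi\to\Re\int f_T^2,\qquad f_T(z)=\mathrm{const}\cdot\frac{z\,T(-i\log z)}{\sqrt{1-z^6}} .
\]
\end{lem}

\begin{proof}
First, $P$ is bounded below for polygons with four legs that converge uniformly to a Jordan domain. Let one free arc float. The potential is $1$ on the wired arcs, $0$ on the other free arc, and $1-P_*^2$ on the floating one. By Lemma \ref{dirichlet}, it is at least $c$ on a fixed crosscut between the wired arcs. The minimum principle gives $1-P_*^2\ge c$.

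Let $h$ be a limit of $H_{\xi_n}$, for bounded $\xi_n\in V(\Omega_n)$. We claim that its inward normal derivative is nonpositive on the wired arcs. Suppose not, and let the value on the arc be $0$. Choose a small curvilinear rectangle with base $J$ in that arc, such that $h\ge0$ in it and $h>c_1>0$ on its top. Approximate it by polygons, and let $\eta$ be the observable with wired top, free sides, and $J$ wired and floating. After an arbitrarily small change of $\theta$ and $c_1$, the solution $\xi_n+\sqrt{c_1}\eta$ has no zeros. On the legs of $J$ we have $|\eta|=P\ge c$ and $\xi_n=o(1)$. So this solution marks $J$, viewed as one vertex, and it marks the reflecting vertices of $J$. By \eqref{bdry}, $H_{\xi_n}-c_1H_\eta\ge-o(1)$ at all unmarked vertices. Its value on $J$ is $-c_1P^2$, which contradicts Lemma \ref{marks}(a). Dually, the derivative is nonnegative on the free arcs.

In the half-plane, $h=\Im\int N_{\xi\xi}(z)\,dz/\prod_j(z-x_j)$. Here $N$ is a bilinear form on the limit of $V(\Omega_n)$, whose values are real polynomials of degree at most $4$, and $N_{\xi\xi'}(x_j)=c_j\xi_j\xi_j'$ with $c_j\ne0$. The claim says that $N$ is semidefinite on $\mathbb R$. So $N_{\xi\xi}N_{\xi'\xi'}-N_{\xi\xi'}^2$ is nonnegative, has degree at most $8$, and has six real zeros. It therefore vanishes. Thus $N_{\xi\xi}=p_0\,p_\xi^2$ for polynomials $p_0,p_\xi$, with $\xi\mapsto p_\xi$ linear and injective. The space has dimension $3$, so $p_0$ is constant and $p_\xi$ ranges over all real quadratics. Returning to the disc gives the statement.
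\end{proof}

\subsection{Precompactness}
In \cite{Che,CLR}, statements of the following type assume a lower bound on the size of most tiles. No such bound is needed here.

\begin{prop}\label{compact}
Consider finitely many sequences of solutions $Z$ on a simply connected open set, with $H_Z$ locally bounded. Along a subsequence there are holomorphic functions $f_Z$, linear in $Z$, such that $H_{ZZ'}\to\Re\int f_Zf_{Z'}$ locally uniformly, up to constants. Where $f_Z,f_{Z'}$ are independent over $\mathbb R$, the pair $(Z,\pm Z')$ is eventually a frame. There the coefficients of $Z''$ converge locally uniformly to those of $f_{Z''}$ in the basis $f_Z,\pm f_{Z'}$.
\end{prop}

\begin{proof}
The statement is local, so we work near the center of the polygons of Lemma \ref{hexagon}. Let one wired arc float, and take the basis $A,B$ of Lemma \ref{space}(b). A bond near the center lies on a simple path between the two other wired arcs, so $\partial_e\Theta>0$. After a change of sign, $(A,B)$ is a frame there. The limit of its span does not contain $T=1$, whose primitive would violate the maximum principle at the floating arc. So $f_A(0),f_B(0)$ are independent, and the map $S$ of this frame converges to a diffeomorphism near $0$.

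\emph{Step 1: zeros persist.} Suppose that $Z_n$ vanishes on a square $e_n\to z_0$, and that $(H_{AZ},H_{BZ})$ converges uniformly to a smooth map. Then its Jacobian vanishes at $z_0$. Otherwise the discrete map would be injective near $z_0$, by \eqref{jac}, also after the perturbation of Lemma \ref{marks}(b). But at a vertex with three marks, three image quadrilaterals have an angle larger than $\pi$.

In particular, the kernel of the restriction of $V(\Omega_n)$ to a square $e_n\to0$ converges to the line of constant polynomials $T$.

\emph{Step 2: bounded coefficients.} We show that the coefficients of $Z$ in $(A,B)$ are bounded near $0$. If not, $Z=\lambda\xi$ on some $e_n\to0$, where $\lambda\to\infty$, and $\xi\in V(\Omega_n)$ converges to $T(\varphi)=\sin(\varphi-\alpha)+t$. By Step 1 we are free to choose $t$. By symmetry, $0\le\alpha<\pi/3$.

Let $q_j$ be the limit of $H_\xi-H_\xi(0)$ on the $j$th arc. Then $q_j-q_{j-1}=(-1)^jT(\pi j/3)^2$ and $\sum q_j=0$. For $t=0$,
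\[
q_j=\tfrac14(-1)^j-\tfrac12\sin(\tfrac{\pi j}3+\tfrac\pi6+2\alpha).
\]
If $\alpha>0$, the signs of $q_0,\dots,q_5$ are $(-,-,+,+,+,-)$. If $\alpha=0$, take a small $t>0$. Then $q_0,q_2,q_3,q_5$ all equal $t/\sqrt3+O(t^2)$, and the signs are $(+,-,+,+,+,+)$. In both cases there are exactly two sign changes around the circle.

Perturb $Z$ so that $\lambda\xi\pm Z$ have no zeros and $\lambda\xi-Z$ marks a vertex $v$ of $e_n$ three times. Normalize $\lambda^2H_\xi-H_Z$ to vanish at $v$. It takes both signs on each marking square, so it has four neighbors of $v$ with alternating signs. By Lemma \ref{marks}(a), each of them is joined to an unmarked boundary vertex by a path of constant sign. These paths use only one diagonal in each square, so paths of opposite signs cannot cross. By \eqref{bdry}, the sign at an unmarked vertex of the $j$th arc is that of $q_j$. This requires four sign changes, a contradiction.

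\emph{Step 3: the limit.} All primitives are now uniformly Lipschitz functions of $S$. They converge along a subsequence, and their limits are harmonic by Lemma \ref{dirichlet} and polarization. Write the limits of $H_{AZ}$ and $H_{BZ}$ as $\Re\int f_Ag$ and $\Re\int f_Bg'$. Apply \eqref{jac} to $Z$ plus combinations of $A,B$. At each point, $\Im\big(\overline{f_A(g+w)}f_B(g'+w)\big)$ has a constant sign for $w\in\mathbb C$. Taking $w$ near $-g$ forces $g=g'$, and we call this function $f_Z$. Step 1, applied to $Z-\alpha_{e_n}A-\alpha'_{e_n}B$, shows that the coefficients converge locally uniformly to those of $f_Z$. The remaining statements follow.
\end{proof}

\subsection{Crossings}
\begin{proof}[End of the proof of Proposition \ref{conv}]
With four legs, Lemma \ref{dirichlet} and Proposition \ref{compact} give $f_\xi f_{\xi'}=-iN_{\xi\xi'}(z)/\prod(z-x_j)$ in the half-plane. Now $\deg N\le2$ and $N_{\xi\xi}N_{\xi'\xi'}=N_{\xi\xi'}^2$. If $\xi$ vanishes on a leg, then $N_{\xi\xi}$ has a double zero at the corresponding point. Put the marked points at $\infty,0,1-\varrho,1$, and let $\xi$ vanish on the first leg. Then $f_\xi^2$ is a multiple of $1/(z(z-1+\varrho)(z-1))$. Its residues must be proportional to $\sin^2\Theta,-1,\cos^2\Theta$. Hence $\sin^2\Theta\to\varrho$, which is \eqref{cross}.
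\end{proof}

The same argument at a second leg shows that $f_A/f_B$ is a nonconstant real M\"obius map. So $f_A,f_B$ are independent at every inner point.

\begin{lem}\label{circuits}
\textup{(a)} There is a universal $c_*>0$ such that, for large $n$, the annulus $2r<|z-z_0|<3r$ contains an open circuit with probability at least $c_*$, whatever the configuration outside $r<|z-z_0|<4r$. The same holds for dual circuits.

\textup{(b)} Let $U=\mathbb C$. Let $\mathcal A_n$ be lattice annuli that contain an open or a dual circuit with probability at least $c$, under $\phi^0$ or $\phi^1$. There is $L=L(c)$ such that, for fixed $z_0,r$ and large $n$, two connected sets on different sides of $\mathcal A_n$ cannot both cross $r<|z-z_0|<Lr$.

\textup{(c)} Suppose moreover that the hole of $\mathcal A_n$ contains a point with image $0$, and that $\mathcal A_n$ and its hole have bounded area in the chart. Then the hole lies in the chart, and its image is bounded.
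\end{lem}

\begin{proof}
(a) This is standard, see \cite{DGP}. Divide a long rectangle, with wired ends and free sides, into three parts. By \eqref{cross}, the middle part is crossed with probability at least $c$. Conditionally on all other bonds, each outer part is cut by a dual path with probability at least $c$. Between two such cuts the boundary condition is free. So the middle part is crossed with probability at least $c^3$ under the free measure. The FKG inequality gives circuits.

(b), (c) For large $L$, with probability above $1-c$ the round annulus contains both an open and a dual circuit. In (b), both would cross $\mathcal A_n$, which leaves no room for a circuit of either type there. In (c), take $\pi r^2$ larger than the area bound. Neither circuit can then stay within $\mathcal A_n$ and its hole, so the hole cannot cross the round annulus.
\end{proof}

\subsection{A zero-one law}
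\begin{proof}[Proof of Proposition \ref{zeroone}]
Every harmonic $2$-jet with nonzero gradient is, up to a constant, the jet of $\lambda\arg M$ for a M\"obius map $M$. For small $\lambda$, the preimage of the half-plane is a small disc. So the charts $z/n$ are conformal on an open set if $\delta_{n,k}\to0$ for all discs inside it. The converse is Proposition \ref{conv}.

For the second claim, pass to a subsequence and couple the environments so that all $\delta_{n,k}$ converge almost surely. Let $\pi_r$ be the probability that conformality fails on a box of side $r$. It does not depend on the position of the box, and separated boxes are independent. The hypothesis gives $(1-\pi_r)^{c/r^2}\ge1/2$, so $\pi_r\le Cr^2$. Cover a bounded set by $O(r^{-2})$ overlapping boxes, and let $r\to0$. By Fatou's lemma, only finitely many of its points have no conformal neighborhood. The definition allows such exceptions, so $\delta_n\to0$ almost surely.
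\end{proof}

\section{Irrelevance of the Disorder}

\subsection{Two facts about i.i.d.\ environments}
K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST} consider any positively associated bond percolation that is invariant under the symmetries of the square lattice. They bound the probability of crossing a rectangle the long way from below by a universal increasing homeomorphism of the probability of crossing it the short way. This applies to $\EE\phi^1$. By planar duality, at each scale either open or dual long crossings have probability at least $c$. Gluing them gives the following.

\begin{lem}\label{rsw}
Fix finitely many polygonal annuli. There is $c>0$ such that, for every law and all large $R$, with $\EE\phi^1$-probability at least $c$ their dilates by $R$ all contain open circuits or all contain dual circuits.
\end{lem}

The second fact is due to Aizenman and Wehr \cite{AW}. We include a proof that allows atoms.

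\begin{lem}\label{unique}
If the law of $\theta_e$ is not a point mass, then $\phi^0=\phi^1$ almost surely.
\end{lem}

\begin{proof}
Put $d_e=\phi^1(e\text{ open})-\phi^0(e\text{ open})$. Let $\Psi$ be the logarithm of the ratio of the wired and free partition functions of $B_R$. Then $|\Psi|\le CR$ and $\partial_e\Psi\ge cd_e$. Give the angles in $B_R$ the density $1+s(\theta_e-\EE\theta_e)/R$. Since $d_e$ changes by a bounded factor with $\theta_e$, we have $\frac d{ds}\EE_s\Psi\ge cR^{-1}\sum_{e\subset B_R}\EE_sd_e$. For bounded $s$ the total density is bounded in $L^2$. Integrating in $s$ and letting $R\to\infty$, the ergodic theorem gives $s\,\EE d_e\le C$ for every $s$.
\end{proof}

\subsection{Vanishing of the mean response}
Let $\mathcal T_n$ be the set of color-preserving translations by vectors of $B_{\sqrt n}$.

\begin{prop}\label{weak}
Consider i.i.d.\ environments with absolutely continuous laws, converging to a law that is not a point mass. Let $\Omega_n$ be rectangles as in Proposition \ref{response}(b), with inner vertices $z_n$ that may depend on the environment. Put $w_e=|\mathcal T_n|^{-1}\sum_{t\in\mathcal T_n}\EE\mu_{e-t}$. Then $\sum_ew_e^2\to0$.
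\end{prop}

\begin{proof}
Suppose that $\sum w_e^2\ge c$ along a subsequence. We will find a monotone observable that is too often close to $0$ for the size of its derivative.

\emph{Step 1: a typical square.} Independently of the environment, choose $e$ with probability proportional to $w_e^2$, and choose $t\in\mathcal T_n$ uniformly. Translate the rectangle, and the rule defining $z_n$, by $t$. Then move $e$ by a symmetry to a fixed square $e_0$ at the origin. The environment is still i.i.d. Write $w=w_e$. By \eqref{area}, $w\le C|\mathcal T_n|^{-1/2}\to0$, and
\begin{equation}\label{moments}
\EE[\mu_{e_0}/w]=1,\qquad\EE[\mathsf a_f/w^2]\le C\quad\text{for every square }f .
\end{equation}
So for large $K$ the event $G=\{\mu_{e_0}\ge w/2,\ \mathsf a_{e_0}\le Kw^2\}$ has probability at least $c$. On $G$, the four triangles of $S(e_0)$ have size of order $w$ and angles bounded below. Our sampling is therefore dominated by area: if $E$ is a set determined by the frame, a uniform point of $S(e_0)$ lies in $E$, with $G$ occurring, with probability at most $C\,\EE|E|$. The same holds in the coordinates $(H_X,H_{XY})$.

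Because $t$ is uniform, the field $(\mu_f/w)_f$ converges in law, along a subsequence, to a stationary field. By recurrence, $\sum_{f\subset B_{R/4}}\mu_f^2/w^2\to\infty$ in probability on $G$, as $n\to\infty$ and then $R\to\infty$.

\emph{Step 2: flatness.} We remove two events of small probability from $G$. First, we require that $e_0$ be at distance at least $c$ from the boundary of its triangle in Proposition \ref{response}(b). Then $S$ covers a disc of fixed radius around the image of the center of $e_0$, which we take as origin.

Second, the gradients of $Q$ on two triangles of $S(e_0)$ lie in two separated short arcs of the unit circle. Divide the circle into finitely many such arcs, and let $E$ be the set where $\nabla Q$ belongs to one of them. By Besicovitch's covering theorem, the points of $E$ around which $E$ has density below $\eta$ at some radius $r\le1$ have area at most $C\eta$. So we may require that both arcs have density at least $c$ in $D(0,r)$, for all $r\in[Cw,1]$. The mean of $\nabla Q$ on these discs then has norm at most $1-c$.

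We now use Dorronsoro's theorem, in the form \cite[Theorem 2.2]{DH}. For a $1$-Lipschitz function, consider the pairs $(z,r)$, in a bounded range, such that it is not within $\eps r$ of an affine function on $D(z,r)$. They have $d^2z\,dr/r$-measure at most $C(\eps)$. So on $G$ the expected number of intervals $[2^jw,2^{j+1}w]$ that contain such a radius for $Q$ at $0$ is at most $C(\eps)$. Pass to a subsequence along which the probability for each $j$ and each rational $\eps$ converges. The limits are summable in $j$. Hence, as $n\to\infty$ and then $R\to\infty$, with probability $\PP(G)-o(1)$ we have:
\begin{itemize}
\item[(F)] for all $r\in[r_Rw,R^2w]$, the function $Q$ is within $o(r)$ of an affine function of slope at most $1-c$ on $D(0,r)$. Moreover, $\sum_{f\subset B_{R/4}}\mu_f^2\ge r_R^4w^2$.
\end{itemize}
Here $r_R\to\infty$ slowly.

A bounded change of basis $(X,Y)$ replaces $Q$ by a multiple of $Q$ minus this affine function. So at any scale well inside the range (F), we obtain flat frames, and conformal charts on $\mathbb C$. Distances change by bounded factors. Glued edges do not appear in these charts, because they reach the apex of the triangle, while all edges in the charts are short.

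\emph{Step 3: circuits.} Consider the annuli $B_{4R}\setminus B_{2R}$ and $B_{R/2}\setminus B_{R/4}$. For each of the four axis directions, add an annulus that surrounds the segment of length $1.1R$ from $e_0$, within distance $R/2$ of it. Let $E_R$ be the set of environments for which open circuits in all six have $\phi^0$-probability above $c_1$, or dual circuits in all six have $\phi^1$-probability above $c_1$. This set is open in the product topology.

By Lemmas \ref{rsw} and \ref{unique}, for small $c_1$ the corresponding event with thinner annuli has probability at least $c$ under the limit law. For large $R$, each bounded translate of that event lies in $E_R$. Along a subsequence, the law of the environment restricted to $G$ converges to a measure with density $g\le1$ with respect to the limit law. Averaging $g$ over translates, the ergodic theorem gives
\[
\liminf_{R}\liminf_n\PP(G\cap E_R)\ge\liminf_R\EE[g\mathbf 1_{E_R}]\ge c\,\EE g>0 .
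\]
By \eqref{moments}, we may also require that $\sum_{f\subset B_{4R}}\mathsf a_f\le CR^2w^2$. Together with (F), this defines an event $G_R$ of probability at least $c_2>0$, for large $R$ and $n\ge n(R)$.

\emph{Step 4: the image of a box.} Let $\Lambda$ be a translate of $B_R$ by at most $R/10$. Let $\Theta$ and $\Theta'$ be its angles from Lemma \ref{space}, with the vertical or the horizontal sides wired, and put $\mathcal M=\Theta+\Theta'-\pi/2$. We claim that, for any realizations in $G_R$ with $R\to\infty$,
\begin{equation}\label{box}
\mathcal M\to0,\qquad\liminf R\,\partial_{e_0}\mathcal M>0 .
\end{equation}
Lemma \ref{circuits}(c), at scale $Rw$, shows that $S(B_{2R})\subset D(0,CRw)$. By (F), the diameter $d$ of $S(B_{R/4})$ is at least $cr_R^2w$. Lemma \ref{circuits}(b), at scale $d$, shows that $\rho=\operatorname{dist}(0,S(\partial\Lambda))\ge cd$.

Now rescale by $\rho$. Suppose that one side of $\Lambda$ has harmonic measure tending to $0$, seen from the origin. By Wolff's lemma, it is cut off by a crosscut of vanishing spherical length that ends on the other three sides. The segment from $e_0$ to that side meets the crosscut. So the images of this segment and of the other three sides are at vanishing spherical distance, while their spherical diameters are bounded below. This contradicts Lemma \ref{circuits}(b).

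Thus $S(\Lambda)/\rho$ converges along subsequences. Then $\sin^2\Theta\to\varrho$ and $\sin^2\Theta'\to1-\varrho$, so $\mathcal M\to0$. Proposition \ref{compact} compares the frame $(A,B)$ of $\Lambda$ with the flat frame. It gives $\partial_{e_0}\Theta=|A\wedge B|_{e_0}\ge c\mu_{e_0}/\rho\ge c/R$, which proves \eqref{box}. By a diagonal argument, the lower limit in \eqref{box} exceeds a fixed $\lambda>0$.

\emph{Step 5: the contradiction.} We use a bound on monotone functions in the spirit of \cite{CCFS}. Fix $\eta>0$, and let $\Psi$ be $\mathcal M$ for the box $B_R$, truncated to $[-2\eta,2\eta]$. Let $\Psi^f$ be its value after $\theta_f$ is replaced by an independent copy $\theta_f'$. Since $\Psi$ is increasing,
\[
\sum_f\EE|\Psi-\Psi^f|=2\,\EE\Big[\Psi\sum_{f\subset B_R}\operatorname{sgn}(\theta_f-\theta_f')\Big]\le C\eta R .
\]
By \eqref{box} and translation invariance, there are $cR^2$ squares $f$ for which $\{|\mathcal M|\le\eta,\ \partial_f\mathcal M\ge\lambda/R\}$ has probability at least $c_2$. The laws are uniformly nondegenerate, so by Proposition \ref{response}(a) each of these squares contributes at least $c\lambda/R$. Hence $c\lambda\le C\eta$, which is false for small $\eta$.
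\end{proof}

\subsection{Concentration}
The averaging over translations below is borrowed from \cite{BKS}.

\begin{prop}\label{conc}
Fix $k$. Let $h_1,\dots,h_k$ be potentials of horizontal or vertical strips of odd width, and let
\[
\Phi_n=\max_z\psi_n(z,h_1(z),\dots,h_k(z)).
\]
Here $z$ ranges over a finite set of inner vertices, and $\psi_n$ is $1$-Lipschitz in each $h_j$. Let $\bar\Phi_n$ be the mean of $\Phi_n$ over the translates of the environment by $\mathcal T_n$. Then $\operatorname{Var}_{\pp_n}\bar\Phi_n\to0$ for every sequence $\pp_n\in\mathcal P$.
\end{prop}

\begin{proof}
At a cost $o(1)$, replace the strips by long rectangles, and add a tiny continuous noise to the angles. Apply Proposition \ref{response}(a) at the maximizing vertices. This gives
\[
(\bar\Phi_n-\bar\Phi_n^f)_+\le C|\theta_f-\theta_f'|\,\ell_f,
\]
where $\ell_f$ is a sum of $k$ averaged responses. By \eqref{area}, $\sum\ell_f^2\le C$. If the laws tend to a point mass, the Efron--Stein inequality concludes. Otherwise $\sum(\EE\ell_f)^2\to0$, by Proposition \ref{weak}.

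Divide the support of $\nu$ into finitely many intervals of length $\eps$. Let $F$ be the conditional mean of $\bar\Phi_n$ given the interval of every $J_e$. By Efron--Stein, the conditional variance is at most $C\eps^2$. Talagrand's inequality \cite{Tal}, for powers of a fixed finite probability space \cite[Theorem 1]{CEL}, states that
\[
\operatorname{Var}F\le C_\eps\sum_f\frac{\|D_f\|_2^2}{1+\log(\|D_f\|_2/\|D_f\|_1)},
\]
where $D_f$ is $F$ minus its mean over the $f$th variable. Here $\sum\|D_f\|_2^2\le C$ and $\sum\|D_f\|_1^2\to0$, so $\operatorname{Var}F\to0$.
\end{proof}

\section{Identification of the Limit}

We now prove Theorem \ref{key}. Lattice positions are divided by $n$. The spinors and potentials of the vertical strips, obtained by a rotation through $-\pi/2$, carry a tilde.

\subsection{A priori bounds}
Fix a small $\eps>0$, and let $G_n=\{\delta_n\le\sqrt{\eps_0}\}$, so that $\PP(G_n)\ge1-\sqrt{\eps_0}$. If $\eps_0$ is small and $n$ is large, the following hold on $G_n$, in $B_{3/4}$, for all $|\tau|\le1$.
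\begin{itemize}
\item[(A)] The potentials $u^\tau,v^\tau$ are within $\eps$ of $\frac12\pm\frac14(y-\tau)$, and $\tilde u^\tau,\tilde v^\tau$ are within $\eps$ of $\frac12\pm\frac14(x-\tau)$.
\item[(B)] The pair $(X,Y)=(X^0,\pm Y^0)$ is a frame, with $S$ injective and within $\eps$ of $-iz/2$.
\item[(C)] Up to signs, the coefficients of $X^\tau,Y^\tau,\tilde X^\tau,\tilde Y^\tau$ are within $\eps$ of $(1,0)$, $(0,1)$, $(1,-1)/\sqrt2$ and $(1,1)/\sqrt2$.
\end{itemize}
Indeed, counterexamples with $\delta_n\to0$ would contradict Propositions \ref{conv} and \ref{compact}. In particular, all these potentials are uniformly Lipschitz functions of $S$.

\subsection{The limit is deterministic}
Suppose that $u^{\tau-\eta}-u^{\tau+\eta}$ exceeds $\sigma$ somewhere in $B_{1/2}$. On $G_n$, its integral over $S(B_{3/4})$ is then at least $c\sigma^3$. By monotonicity in $\tau$, the set of such $\tau$ has measure at most $C\eta/\sigma^3$. Take $\eta=2/\sqrt n$. Along a subsequence, for almost every $\tau$, these differences tend to $0$ uniformly, in probability on $G_n$. The same holds for the other three families. Choose $\tau_0$ so that every $\tau\in\mathcal D=(\pm\tau_0+\mathbb Q)\cap(-1,1)$ has this property.

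Let $\Gamma_n$ be the set of points
\[
\big(z,\ (u^\tau(z),v^\tau(z),\tilde u^\tau(z),\tilde v^\tau(z))_{\tau\in\mathcal D}\big),\qquad z\text{ a vertex in }B_{1/2},
\]
in a compact product space. Consider the distance from $\Gamma_n$ to a fixed point over $B_{1/3}$, truncated at $1/10$. Its negative is a uniform limit of functionals as in Proposition \ref{conc}. By the choice of $\mathcal D$, averaging over $\mathcal T_n$ changes it by $o(1)$ on $G_n$. Pass to a subsequence, and remove from $G_n$ an event of vanishing probability. Then, over $B_{1/4}$, the sets $\Gamma_n$ converge to one deterministic set $\Gamma$, for every choice of environments in $G_n$.

Since $\PP(G_n)>1/2$, the event $G_n$ meets its image under any symmetry. So $\Gamma$ is invariant under the maps induced by small rational translations, and by the reflections in the two axes.

\subsection{The profile}
We do not yet know that the potentials are continuous in $z$, so we first construct a substitute for $z$. Put $\chi(s)=\max(-\frac12,\min(\frac12,4s))$, and define on $\Gamma$
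\[
\zeta=\zeta_1+i\zeta_2=\int_{-1}^1\chi(\tilde u^\tau-\tilde v^\tau)\,d\tau+i\int_{-1}^1\chi(u^\tau-v^\tau)\,d\tau .
\]
The integrals make sense by monotonicity in $\tau$. By (A), $|\zeta-z|\le C\eps$, and the integrands are constant near $\tau=\pm1$. Hence $\zeta$ transforms exactly as $z$ does under the symmetries of $\Gamma$.

Choose environments in $G_n$, and a subsequence along which all primitives converge as functions of $S$. By (A) and (C), $\zeta-2iS$ is $C\eps$-Lipschitz in $S$. So $\zeta$ is a bi-Lipschitz function of $S$, and the coordinates $u^\tau,v^\tau$ of $\Gamma$ are Lipschitz functions of $\zeta$. The symmetries now give one deterministic function $h$ with
\[
u^\tau=h(\zeta_2-\tau),\qquad v^\tau=h(\tau-\zeta_2).
\]
This holds for $\zeta,\tau$ in a neighborhood of $0$ that does not depend on $\eps$, and it extends to $\tau\notin\mathcal D$ by monotonicity. By (C), $|h'(\cdot-\tau)-h'|\le C\eps$ almost everywhere, for every small $\tau$. With (A), this gives $|h'-\frac14|\le C\eps$. Thus $\zeta_2$ and $Q$ are functions of $\Re S$, and $Q$ has slope at most $C\eps$.

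Write $u=u^0$, $v=v^0$ and $s=H_{XY}$ for the limits. Take a point where the limits of all primitives of $X,Y,X^\tau$ are differentiable, and zoom in slowly as $n\to\infty$. After a change of basis the frames are flat. By Proposition \ref{compact}, at that point there are $\alpha$ near $1$ and $\alpha'$ such that
\begin{gather*}
du^\tau=\alpha^2du+2\alpha\alpha'ds+\alpha'^2dv,\\
dH_{XX^\tau}=\alpha\,du+\alpha'ds,\qquad dH_{YX^\tau}=\alpha\,ds+\alpha'dv .
\end{gather*}
Since $u^\tau,u,v$ depend only on $\Re S$, we get $\alpha'=0$ almost everywhere. Then $H_{XX^\tau}$ depends only on $\Re S$, and $H_{YX^\tau}$ only on $\Im S$, so $\alpha$ is constant. Hence $h'(\cdot-\tau)$ is proportional to $h'$ for each small $\tau$, and
\[
h'(y)=ae^{my},\qquad|a-\tfrac14|+|m|\le C\eps .
\]

\subsection{Return to lattice coordinates}
We show that $\zeta=z$ on $\Gamma$. By the symmetries, it is enough to show that $z$ determines $\zeta$. Suppose that two values of $\zeta$ lie over one point $z$. By translation invariance this happens over every point near $0$. So the image under $S$ of every small box there has diameter at least a fixed $d>0$, for large $n$.

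Take $k$ disjoint boxes near $0$. Call one of them good if the annulus between it and the concentric box of half its size contains an open or a dual circuit with $\phi^1$-probability at least $c_0$. By Lemma \ref{rsw}, for a universal $c_0$, each box is good with probability at least $c_0$. We may assume that $\sqrt{\eps_0}<c_0/2$. Then some environment in $G_n$ has $c_0k/2$ good boxes, and one of them has $S$-area at most $C/k$. Let $k\to\infty$ slowly. The limit of $Q$ is smooth, so at scale $k^{-1/2}$ the frames are flat after a change of basis. By Lemma \ref{circuits}(c), the image of the inner box has diameter $O(k^{-1/2})$. This is a contradiction.

We have obtained the limits of $H_X$ and $H_Y$ stated in Theorem \ref{key}. Every limit $s$ of $H_{XY}$ is a Lipschitz function of $z$, which could still be random.

To identify it, approximate each rational disc $D$ by polygons invariant under a quarter turn. For a rational arc $J$ of directions, consider the potential at the center when $J$ is wired. Pass to a subsequence and a coupling in which $\mathbf 1_{G_n}$, the function $s$ on this event, and these values converge almost surely. Call the limits of the latter $\omega(D,J)$.

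Fix $z_0$, and disjoint discs $D_j\to z_0$ whose radii are comparable to their distance from $z_0$. Suppose that $s$ is differentiable at $z_0$. Zooming in and applying Propositions \ref{flat} and \ref{conv}, we see that $\omega(D_j,J)$ converges to the probability of leaving the unit disc through $J$, for the Brownian motion of the constant metric
\[
|dS|^2-dQ^2=4(ds^2-du\,dv)=4(ds^2+a^2dy^2),
\]
evaluated at $z_0$. The variables $\omega(D_j,J)-\omega(D_j,iJ)$ are independent, bounded and centered. By the law of large numbers, their limit is $0$. So the exit law is invariant under a quarter turn, and so is its covariance. The metric is therefore a multiple of $dx^2+dy^2$, which means that $ds=\pm a\,dx$. By Fubini's theorem this holds almost surely at almost every $z_0$. Since $\zeta-2iS$ is $C\eps$-Lipschitz, the sign is negative. Removing a last event of vanishing probability from $G_n$ completes the proof of Theorem \ref{key}.\qed

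\section*{Appendix A}

We prove that $\beta_*=\beta_c$, by a sharp threshold argument similar to that of \cite{BD}. Call an annulus good if it has the property of Lemma \ref{circuits}(a) at $\beta_*$. Disjoint annuli are good independently, with a probability that tends to $1$ with their size. So the origin is almost surely surrounded by infinitely many dual circuits, and $\beta_*\le\beta_c$.

Except with probability $r^{-10}$, a given vertex is surrounded by $c\log r$ disjoint good annuli with radii between $\sqrt r$ and $r$. Almost surely this holds for all large $r$ and all vertices of $B_{100r}$. For $\beta\ge\beta_*$, a dual path from such a vertex to distance $r$ then has probability at most $r^{-c}$.

Let $\mathcal C_n$ be the event that $[0,2n]\times[0,n]$ is crossed the long way, for dyadic $n$, and put $k=(\log n)^{1/3}$. By a Peierls estimate, except with probability $e^{-k}$, the rectangle is traversed by a chain of at most $Ck^2$ interlocking good annuli of size $n/k$. These probabilities are summable. So almost surely $\phi_{\beta_*}(\mathcal C_n)\ge e^{-Ck^2}$ for large $n$.

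Work in a large wired box, and put $I_e=\phi(\mathcal C_n\mid e\text{ open})-\phi(\mathcal C_n\mid e\text{ closed})$. Condition on $e$ being closed, and explore its dual cluster. The remaining dual bonds are dominated by their law given that $e$ is open. So $I_e$ is at most the probability that this cluster blocks $\mathcal C_n$, and $I_e\le n^{-c}$ for all $e$. Graham and Grimmett \cite{GG} show that, for a positive measure satisfying the FKG lattice condition and an increasing event of probability $p$,
\[
\sum_eI_e\ge c\,p(1-p)\log\frac1{2\max_eI_e}.
\]
Hence $\frac d{d\beta}\log\frac p{1-p}\ge c\log n$ for $p=\phi_\beta(\mathcal C_n)$. For $\beta>\beta_*$ this gives $\phi^1_\beta(\mathcal C_n)\ge1-n^{-c'}$ for large $n$, and the same holds for the transposed rectangles. By the Borel--Cantelli lemma, all large rectangles are crossed. These crossings form an infinite cluster, so $\beta_c\le\beta_*$.

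\section*{Appendix B}

We prove Theorem \ref{main}(ii) for any sequence of environments in which the charts $z/n$ are conformal. Draw $\gamma$ as a simple curve inside the polygon, and map it to $(\mathbb H,0,\infty)$. Let $g_t$ and $W_t$ be its Loewner maps and driving function.

\emph{The driving function.} Reveal the squares one at a time along $\gamma$, until $t$ or $|W_t|$ exceeds a fixed number. Each step changes $t$ and $W_t$ by $o(1)$, by the Beurling estimate. Fix a distant disc that the curve cannot reach in this time. For edges in the disc, the conditional expectation $X^{(t)}$ of Smirnov's observable is a martingale. By the domain Markov property, it is the spinor of the polygon of unrevealed squares around the disc. Propositions \ref{conv} and \ref{compact} give, uniformly over the past,
\[
H_{X^{(t)}X^{(0)}}(z')-H_{X^{(t)}X^{(0)}}(z)=\pm\Re\int_z^{z'}f_tf_0+o(1),\qquad f_t^2=\frac{g_t'}{\pi i\,(g_t-W_t)} .
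\]
The sign never changes, because $X^{(t)}$ is a convex combination of its two possible successors, with weights bounded below.

Stop whenever $t$ has increased by $\eps^2$ or $W_t$ has moved by $\eps$. The Loewner equation gives
\[
\frac{\Delta f_t}{f_t}=\frac{\Delta W}{2(g_t-W_t)}+\frac{\frac38(\Delta W)^2-2\Delta t}{(g_t-W_t)^2}+O(\eps^3).
\]
Varying $z,z'$, we find that $\Delta W$ and $(\Delta W)^2-\frac{16}3\Delta t$ have conditional means $O(\eps^3)$ for large $n$. By the Skorokhod embedding argument of \cite[Section 3.3]{LSW}, these estimates imply that $W$ converges in law to $\sqrt{16/3}$ times a Brownian motion. The same holds for the reversed curve.

\emph{The curve.} Sheffield and Sun \cite[Theorem 1.1]{SS} prove that simple curves converge uniformly in law to SLE$(\kappa)$, $\kappa<8$, under the following condition. For each $z$ in a countable dense set, and in both directions, the radial driving function seen from $z$ and its lifetime must converge in law to those of SLE$(\kappa)$.

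Fix $z$, and stop when $\arg(g_t(z)-W_t)$ leaves $(\eps,\pi-\eps)$. Up to this time, radial convergence follows from chordal convergence. At this time one arc, say the free one, has harmonic measure about $\eps/\pi$ from $z$. Map the slit domain to the unit disc, sending $z$ to $0$, and draw a crosscut at distance $\sqrt\eps$ from that arc. If the curve later passes the crosscut, there is a dual path from the free arc to it. Declaring the crosscut free only increases the probability of such a path. By Proposition \ref{conv}, this probability is then small for small $\eps$, in the limit $n\to\infty$. If the curve does not pass the crosscut, the remaining radial capacity and the remaining variation of the driving function are both small. So the condition of \cite{SS} holds. Uniform convergence of the uniformizing maps transfers the conclusion to $\Omega$.

\end{document}
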